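\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{xcolor}
\usepackage{mdframed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}{Definition}
\newtheorem{mdresult}{Result}
\newenvironment{result}{\begin{mdframed}[backgroundcolor=black!8,hidealllines=true]\begin{mdresult}}{\end{mdresult}\end{mdframed}}
\newenvironment{tbox}{\begin{mdframed}}{\end{mdframed}}

\newcommand{\eps}{\varepsilon}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\card}[1]{\lvert #1\rvert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bits}{\{0,1\}}
\newcommand{\RS}{\mathrm{RS}}
\newcommand{\thRS}{\theta_{\mathrm{RS}}}
\newcommand{\Enc}{\mathrm{Enc}}
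\newcommand{\SAT}{\mathrm{SAT}}
\newcommand{\UNSAT}{\mathrm{UNSAT}}
\newcommand{\collapse}{\mathsf{coNP}\subseteq\mathsf{NP}/\mathrm{poly}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cC}{\mathcal{C}}

\title{On the Limits of Lossy Sparsification for Vertex Cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Vertex cover has a kernel with $O(k^2)$ bits, and Dell and van Melkebeek (JACM 2014) proved that the exponent $2$ is optimal unless $\collapse$. We study how much of this barrier remains when the kernel may be \emph{lossy}, that is, when it only has to preserve solutions approximately. Our lower bounds apply to lossy kernels and also to interactive protocols, whose cost is the total number of bits sent to an unbounded oracle:
\begin{itemize}
\item For every $\delta>0$, there is no $(1+(\log k)^{-4/\delta})$-approximate kernel or protocol with $O(k^{2-\delta})$ bits unless $\collapse$. The previous argument gives nothing superlinear once the ratio is $1+1/\sqrt{k}$.
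\item For some absolute constant $\eps_0>0$, there is no $(1+\eps_0)$-approximate kernel or protocol with $O(k^{1+1/(2\log\log k)})$ bits unless $\mathsf{coNP}$ has nondeterministic circuits of size $n^{O(\log\log n)}$.
\item The best exponent of $k$ achievable by $(1+\eps)$-approximate protocols for all constant $\eps>0$ \emph{equals} the density exponent of Ruzsa--Szemer\'edi graphs with linear-size induced matchings, assuming that $\collapse$ fails even in its infinitely-often form. This sharpens, and proves a converse to, an implication of Fomin, Le, Lokshtanov, Saurabh, Thomass\'e, and Zehavi (ESA 2023).
\end{itemize}
All three lower bounds come from one reduction. It stores encoded formulas on the induced matchings of a dense graph and reads them through a single short PCP of proximity that does not depend on the formulas.
\end{abstract}

\section{Introduction}\label{sec:intro}

Before running an expensive algorithm on a hard instance, one would like to make the instance as small as possible. Kernelization asks how far this can be done in polynomial time, and its standard example is the \emph{vertex cover} problem. Deciding whether a graph has a vertex cover of size $k$ reduces to the same question on a graph with at most $2k$ vertices~\cite{NT75}, and so to an instance of $O(k^2)$ bits. The reduced graph may be dense. Dell and van Melkebeek~\cite{DvM14} showed that it cannot be sparsified: a kernel with $O(k^{2-\delta})$ bits would imply $\collapse$ and collapse the polynomial hierarchy.

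Many graph properties that cannot be sparsified exactly can be sparsified approximately. The corresponding notion for kernels is due to Lokshtanov, Panolan, Ramanujan, and Saurabh~\cite{LPRS17}. An $\alpha$-approximate, or lossy, kernel reduces the input to a small instance such that any solution of the small instance can be lifted to the input while losing a factor of at most $\alpha$. Several problems that have no exact polynomial kernel have $(1+\eps)$-approximate ones~\cite{LPRS17}. For vertex cover, Fomin, Le, Lokshtanov, Saurabh, Thomass\'e, and Zehavi~\cite{FLLSTZ23} showed that two calls to an oracle, on instances of size $O(k^{1.5})$, give a $1.721$-approximation. They also related the existence of a $(1+\eps)$-approximation of similar size to a problem in extremal graph theory. This leaves the following question:
\begin{quote}
\emph{Can vertex cover be compressed to subquadratic, or even linear, size if we are willing to lose a factor of $1+\eps$?}
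\end{quote}
The lower bound of~\cite{DvM14} says little here. It applies to instances with $k<1/\eps$, on which approximate solutions are exact, and so it only gives a bound of about $1/\eps^2$ bits. We are not aware of any earlier superlinear lower bound for $\eps\geq 1/\sqrt{k}$.

Our \underline{first contribution} is a negative answer. The quadratic barrier persists for $\eps=1/\mathrm{polylog}(k)$, and near-linear size is impossible even for a constant $\eps$. These bounds leave open subquadratic size for constant $\eps$. Our \underline{second contribution} is to show that, for protocols, this remaining case is \emph{equivalent} to a well-known open problem on Ruzsa--Szemer\'edi graphs.

\paragraph{Definition of the Model.} We use the approximate version of the oracle communication model of~\cite{DvM14}; see~\cite{FLLSTZ23} for the closely related lossy kernelization protocols. Let $\tau(G)$ denote the minimum size of a vertex cover of $G$.

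\begin{definition}\label{def:protocol}
An \emph{$\alpha(n)$-approximate protocol} of \emph{cost} $q(n)$ has two players. Alice receives an $n$-vertex graph $G$, runs in polynomial time, and may toss coins. Bob receives no input, and is deterministic and computationally unbounded. Alice sends self-delimiting messages of total length at most $q(n)$, and Bob answers each of them. We require that:
\begin{enumerate}
\item[(P1)] In every run, Alice either aborts or outputs a vertex cover of size at most $\alpha(n)\cdot\tau(G)$.
\item[(P2)] For every $G$, some outcome of the coins does not lead to an abort.
\end{enumerate}
\end{definition}

The number of rounds is unrestricted and Bob's answers are free. The definition includes deterministic and zero-error randomized protocols. It does not include protocols that may miss the ratio without noticing.

An $\alpha(k)$-approximate kernel with $q(k)$ bits gives an $\alpha(n)$-approximate protocol of cost $O(q(n))$: Alice runs the reduction with $k:=n$, sends the reduced instance, receives an optimal solution, and lifts it. This works even if the reduced instance belongs to a different optimization problem. Hence, each of our lower bounds holds for lossy kernels with $k$ in place of $n$.

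\subsection{Our Results and Techniques}\label{sec:results}

\paragraph{Ratios Close to One.} Sending the adjacency matrix is an exact protocol of cost $O(n^2)$. We prove that this is essentially optimal even when the output may exceed the optimum by a $1/\mathrm{polylog}(n)$ fraction.

\begin{result}\label{res:polylog}
Unless $\collapse$, for no constant $\delta\in(0,1)$ does vertex cover have a $(1+(\log n)^{-4/\delta})$-approximate protocol of cost $O(n^{2-\delta})$.
\end{result}

In particular, no kernelization scheme running in time $\mathrm{poly}(n/\eps)$ produces $(1+\eps)$-approximate kernels with $\mathrm{poly}(1/\eps)\cdot k^{2-\delta}$ bits. The full statement (Theorem~\ref{thm:polylog}) is a tradeoff. It also shows that the ratio $1+(\log n)^{-b}$ requires cost $n^{1+\Omega(b)}$ for arbitrarily small constant $b>0$.

\paragraph{Constant Ratios.} A $2$-approximation needs no communication, and for every $\delta>0$ some ratio below $2$ is achievable with oracle calls of total size $O(k^{1+\delta})$~\cite{FLLSTZ23}. We show that near-linear cost cannot give ratios arbitrarily close to one.

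\begin{result}\label{res:constant}
There is a constant $\eps_0>0$ such that vertex cover has no $(1+\eps_0)$-approximate protocol of cost $O(n^{1+1/(2\log\log n)})$, unless $\mathsf{coNP}$ has nondeterministic circuits of size $n^{O(\log\log n)}$.
\end{result}

Under this assumption, vertex cover has no approximate kernelization scheme of size $f(\eps)\cdot k\cdot\mathrm{polylog}(k)$, whatever the function $f$.

\paragraph{The Optimal Exponent.} A Ruzsa--Szemer\'edi (RS) graph~\cite{RS78} is a graph whose edges are partitioned into induced matchings of equal size. Let $\RS(N,r)$ be the largest number of matchings in a bipartite RS graph with $N$ vertices on each side and matchings of size at least $r$, and define
\[
\thRS:=\sup_{0<\beta<1}\ \limsup_{N\to\infty}\ \frac{\log \RS(N,\beta N)}{\log N}\ \in[0,1].
\]
In other words, $1+\thRS$ is the exponent of the number of edges in the densest RS graphs with linear-size matchings. For small constant $\beta$, the number $\RS(N,\beta N)$ lies between $N^{\Omega(1/\log\log N)}$~\cite{FLNRRS02} and $o(N)$~\cite{RS78}; see~\cite{FHS17,Pratt25} for background.

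Fomin et al.~\cite{FLLSTZ23} gave a randomized $(1+\eps)$-approximate protocol with $O(t)$ oracle calls of size $O(t\cdot k^{1.5})$, where $t$ bounds the number of induced matchings of size $\Omega(\eps k)$ in an RS graph on $O(k)$ vertices. We show that RS graphs govern all protocols for this problem.

\begin{result}\label{res:exponent}
Unless $\collapse$ holds for infinitely many input lengths, $1+\thRS$ is the infimum of the exponents $\kappa$ such that vertex cover has a $(1+\eps)$-approximate protocol of cost $O_\eps(n^{\kappa})$ for every constant $\eps>0$.
\end{result}

We do not determine $\thRS$. By Result~\ref{res:exponent}, extending Result~\ref{res:polylog} to a constant ratio $1+\eps(\delta)$ is the same as proving $\thRS=1$. The upper bound in Result~\ref{res:exponent} uses many rounds, so kernels could still obey a stronger lower bound.

\subsection*{Overall Proof Strategy}

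Following Fortnow and Santhanam~\cite{FS11} and Dell and van Melkebeek~\cite{DvM14}, we rule out cost $T$ by packing about $T$ short formulas into one graph whose optimum reveals whether at least one of them is satisfiable. For lossy kernels, the packing must also create a gap, as in the gap-creating compositions of~\cite{LPRS17}. The difficulty is that we need $T$ close to $n^2$ and an additive gap close to $n$. If each formula has its own gadget, then a typical gadget has very few edges, and a cover can pay for all of them at a negligible price.

We therefore give no formula its own gadget. We split the formulas into rows, one for each induced matching of an RS graph. Each row is encoded with an error-correcting code, and the codeword is written on the matching by keeping the edges that correspond to ones. A solution selects a row by confining its independent set to the vertices of one matching. As this matching is induced, no other row constrains the solution. This way of isolating one matching is the basis of the one-way communication lower bound of Goel, Kapralov, and Khanna~\cite{GKK12} for matching; see also~\cite{DGR25} for vertex cover.

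In our reduction, the solution then has to prove that it selected a matching, and that the vertices it dropped from this matching spell the codeword of \emph{some} row containing a satisfiable formula. This statement does not mention the input formulas. So a single PCP of proximity of near-linear length serves all the rows. If every formula is unsatisfiable, then the claimed codeword is far from the stored one, and the solution must pay either for many disjoint stored edges or for many violated clauses of the PCP.

\paragraph{Organization.} Section~\ref{sec:prelim} lists the tools we use. Section~\ref{sec:composition} contains the reduction and turns any RS graph into a lower bound. Sections~\ref{sec:polylog},~\ref{sec:constant}, and~\ref{sec:exponent} derive Results~\ref{res:polylog},~\ref{res:constant}, and~\ref{res:exponent}, and can be read in any order. The appendix has two deferred proofs and an extension to other problems.

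\section{Preliminaries and Notation}\label{sec:prelim}

\paragraph{Notation.} We write $[t]:=\set{1,\ldots,t}$, and logarithms are in base two. The set of endpoints of a matching $M$ is $V(M)$. The matching is \emph{induced} if no other edge of the graph has both endpoints in $V(M)$. An \emph{$(N,r,t)$-RS graph} is a bipartite graph with $N$ vertices on each side whose edges are partitioned into $t$ induced matchings of size $r$. Deleting edges keeps the matchings induced, so we can always decrease $r$ or $t$.

Circuits are Boolean with fan-in two, and their size counts the inputs. We encode CNF formulas as binary strings in such a way that an encoding can be padded to any greater length. $\SAT$ is the set of strings that encode satisfiable formulas, and $\UNSAT_s:=\bits^s\setminus\SAT$. A formula of length $s$ has at most $s$ variables, so we view its assignments as elements of $\bits^s$. If the sets $\UNSAT_s$ have nondeterministic circuits of size $s^{O(1)}$, then $\collapse$.

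\paragraph{Covering Tuples.} The next fact is the counting step of~\cite{FS11,DvM14}. Its proof is in Appendix~\ref{app:cover}.

\begin{proposition}[cf.~\cite{FS11,DvM14}]\label{prop:cover}
Let $W\subseteq\bits^s$ and $T\geq 1$, and let $\pi$ be a function on $W^T$ that takes at most $2^T$ values. There is a set $\Pi$ of at most $s+1$ values of $\pi$ such that every $x\in W$ is an entry of some tuple $\bx\in W^T$ with $\pi(\bx)\in\Pi$.
\end{proposition}

\paragraph{A Family of RS Graphs.} We use the following interpolation between the constructions of Behrend, Ruzsa, and Szemer\'edi~\cite{Behrend46,RS78} and of Fischer et al.~\cite{FLNRRS02}. Its proof is in Appendix~\ref{app:rs}.

\begin{proposition}\label{prop:rs}
For all integers $d,P\geq 2$, there is an $(N,r,t)$-RS graph with
\[
N=(2dP)^d,\qquad r\geq \frac{N}{8P^2},\qquad \frac{(P/5)^d}{dP^2}\leq t\leq N.
\]
\end{proposition}

\subsection*{Previously Known Results on Codes and PCPs}

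We need a good code with small encoding circuits whose distance holds in a one-sided sense.

\begin{proposition}[cf.~\cite{Spielman96}]\label{prop:code}
There is a constant $\gamma\in(0,1)$ such that for all integers $1\leq \ell\leq\gamma L$, there is a map $\Enc:\bits^\ell\to\bits^L$, computed by a circuit of size $O(L)$, with the following property. For all $x\neq x'$, at least $\gamma L$ positions $j$ have $\Enc(x)_j=1$ and $\Enc(x')_j=0$.
\end{proposition}

Spielman~\cite{Spielman96} constructs codes of constant rate and constant relative distance with linear-size encoding circuits. To obtain the form above, follow each codeword by its bitwise complement, and pad messages and codewords with zeros. Each position where two original codewords differ then gives one position of the required kind.

We also need PCPs of proximity, or assignment testers~\cite{BGHSV06,DR06}, of near-linear size. These were constructed by Dinur~\cite[Section~9]{Dinur07}, building on Ben-Sasson and Sudan~\cite{BS08}.

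\begin{proposition}[\cite{Dinur07,BS08}]\label{prop:pcp}
There is a constant $\rho\in(0,1)$ for which the following holds. For every satisfiable circuit $\cC$ of size $S$ with input variables $X$, there is a $3$-CNF formula $\Phi$ on variables $X\cup Y$ with $S\cdot(\log S)^{O(1)}$ clauses such that:
\begin{enumerate}
\item Every input accepted by $\cC$ extends to a satisfying assignment of $\Phi$.
\item If an assignment to $X$ has Hamming distance at least $\eta\card{X}$ from every input accepted by $\cC$, then each of its extensions violates at least a $\rho\eta$ fraction of the clauses of $\Phi$.
\end{enumerate}
\end{proposition}

In~\cite{Dinur07}, the output is a system of binary constraints over a constant-size alphabet. Writing each auxiliary symbol in binary and each constraint as $O(1)$ clauses changes the size and $\rho$ by constant factors only.

\section{From Ruzsa--Szemer\'edi Graphs to Lower Bounds}\label{sec:composition}

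The goal of this section is the following lemma, from which all our lower bounds follow. Informally, it says that an RS graph with $rt$ edges forces cost about $(rt)^2$ on graphs with about $N^2$ vertices.

\begin{lemma}\label{lem:main}
There are absolute constants $c>0$ and $C\geq 2$ for which the following holds. Suppose an $(N,r,t)$-RS graph with $t\leq N$ exists, and let $s\geq C$ be an integer with $s^C\leq r$. Suppose that for all $N^2\leq n\leq N^2\log^C N$, some protocol has
\[
\text{ratio }\ \alpha(n)\leq 1+c\cdot (r/N)^2\qquad\text{and}\qquad \text{cost }\ q(n)\leq c\cdot (rt)^2/s.
\]
Then $\UNSAT_s$ has a nondeterministic circuit of size $N^{O(1)}$, where the polynomial depends only on the running time of the protocol.
\end{lemma}

We set $c:=\rho\gamma/100$ and let $C$ be sufficiently large. Throughout the section, we fix the RS graph and $s$.

\subsection*{Selecting a Matching with a Small Circuit}

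Our PCP has to verify that a set of vertices is the vertex set of one of the matchings. The list of these sets can be much longer than the number of vertices. Squaring the graph solves this problem.

\begin{claim}\label{clm:square}
There is an $(N^2,r^2,t^2)$-RS graph $R$, with matchings $M_1,\ldots,M_{t^2}$, and a circuit of size $O(N^2)$ with at most $N^2$ inputs whose possible outputs are exactly the indicator vectors of $V(M_1),\ldots,V(M_{t^2})$.
\end{claim}
\begin{proof}
Let the given graph have sides $A,B$ and matchings $M'_1,\ldots,M'_t$. The sides of $R$ are $A\times A$ and $B\times B$. For each $(a,b)\in[t]^2$, the graph $R$ has the matching that joins $(u_1,u_2)$ to $(v_1,v_2)$ whenever $(u_1,v_1)\in M'_a$ and $(u_2,v_2)\in M'_b$. These matchings are edge-disjoint and have size $r^2$. Suppose an edge of $R$ has both endpoints in the vertex set of matching $(a,b)$. Its two coordinates are then edges inside $V(M'_a)$ and $V(M'_b)$, so they belong to $M'_a$ and $M'_b$. Thus each matching of $R$ is induced.

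The circuit reads $a$ and $b$ in binary and treats an index outside $[t]$ as $1$. It looks up the indicator vectors of $V(M'_a)$ and $V(M'_b)$ in a table, using $O(tN)=O(N^2)$ gates. Each output is the AND of two of these bits.
\end{proof}

Let $U$ be the vertex set of $R$, so $\card{U}=2N^2$. Fix an order on $U$, and order the edges of each $M_i$ by their left endpoints. For $y\in\bits^{r^2}$, define
\[
I(i,y):=V(M_i)\setminus\set{\text{left endpoint of the $j$-th edge of $M_i$} : y_j=1}.
\]

\subsection*{The Reduction}

Let $p:=\lfloor\gamma r^2/s\rfloor$ and $T:=p\cdot t^2$. As $s^C\leq r$ and $s\geq C$, we have $\gamma r^2\geq s$, and so
\begin{equation}\label{eq:T}
T\geq \gamma\cdot (rt)^2/(2s).
\end{equation}
Let $\Enc:\bits^{ps}\to\bits^{r^2}$ be the code of Proposition~\ref{prop:code}. A \emph{row} is a sequence of $p$ strings of length $s$. We view a tuple $\bx\in(\bits^s)^T$ as a list of rows $\bx_1,\ldots,\bx_{t^2}$.

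We first define a circuit $\cC$ that does not depend on $\bx$. Its input consists of a vector $z\in\bits^U$, an input to the circuit of Claim~\ref{clm:square} (which selects a matching $M_i$), a row $\mathbf{y}$, an index $h$, and an assignment $w\in\bits^s$. It accepts iff:
\begin{enumerate}
\item[(C1)] $h\in[p]$ and the $h$-th string of $\mathbf{y}$ encodes a formula that $w$ satisfies; and
\item[(C2)] $z$ is the indicator vector of $I(i,\Enc(\mathbf{y}))$.
\end{enumerate}
This circuit is satisfiable, and its set $X$ of inputs has size $\card{X}\leq 2N^2+N^2+3r^2\leq 6N^2$.

The size of $\cC$ is $O(N^2\log N)$. Indeed, (C1) needs a multiplexer and a formula evaluator of size $s^{O(1)}\leq r$. For (C2), the indicator vector of $V(M_i)$ and the codeword $\Enc(\mathbf{y})$ take $O(N^2)$ gates. Given these two strings, a multitape Turing machine computes $I(i,\Enc(\mathbf{y}))$ in linear time: it scans the indicator vector and consumes one bit of the codeword at each left vertex of $M_i$. A machine running for $L$ steps can be simulated by a circuit of size $O(L\log L)$~\cite{PF79}.

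Let $\Phi$ be the formula that Proposition~\ref{prop:pcp} gives for $\cC$. We may assume that each clause has exactly three literal occurrences and that each variable in $Y$ occurs in $\Phi$. By repeating all clauses equally often, we may also assume that the number $m$ of clauses satisfies $N^2\leq m\leq N^2(\log N)^{O(1)}$. The number of variables is then $\nu\leq 6N^2+3m\leq 9m$. Let $\mathrm{occ}(\xi)$ denote the number of occurrences of a variable $\xi$.

\begin{tbox}
\underline{The graph $G(\bx)$ for a tuple $\bx\in(\bits^s)^T$.}
\begin{enumerate}
\item For each variable $\xi\in X\cup Y$, create two sets $\mathsf{T}_\xi$ and $\mathsf{F}_\xi$ of $\mathrm{occ}(\xi)+1$ vertices each, and add all edges between them.
\item For each clause of $\Phi$, create a triangle with one corner for each literal occurrence. Join a corner to all of $\mathsf{T}_\xi$ if its literal is $\xi$, and to all of $\mathsf{F}_\xi$ if its literal is $\neg\xi$.
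\item\label{step:data} Call the $j$-th edge of $M_i$ \emph{stored} if $\Enc(\bx_i)_j=1$. For each stored edge $(u,v)$ of $R$, add all edges between $\mathsf{F}_{z_u}$ and $\mathsf{F}_{z_v}$.
\end{enumerate}
\end{tbox}

The first two steps are the textbook reduction from $3$-SAT, with weights on the variables. Only Step~\ref{step:data} depends on $\bx$. The graph has $n:=9m+2\nu$ vertices, so $N^2\leq n\leq N^2\log^C N$. Define
\[
K:=2m+\sum_{\xi}(\mathrm{occ}(\xi)+1)=5m+\nu\leq 14m.
\]

\begin{claim}\label{clm:yes}
If some entry of $\bx$ is in $\SAT$, then $\tau(G(\bx))\leq K$.
\end{claim}

\begin{claim}\label{clm:no}
If no entry of $\bx$ is in $\SAT$, then $\tau(G(\bx))>(1+c\cdot(r/N)^2)\cdot K$.
\end{claim}

We first derive the lemma from these two claims.

\begin{proof}[Proof of Lemma~\ref{lem:main} (assuming Claims~\ref{clm:yes} and~\ref{clm:no})]
Call a run of the protocol on $G(\bx)$ \emph{rejecting} if Alice outputs a cover of size more than $(1+c(r/N)^2)K$. If some entry of $\bx$ is in $\SAT$, then no run is rejecting, by Claim~\ref{clm:yes} and Property~(P1). If $\bx\in(\UNSAT_s)^T$, then some run is rejecting, by Claim~\ref{clm:no} and Property~(P2). In the latter case, fix one such run and let $\pi(\bx)$ be its transcript.

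Bob has no input and is deterministic, so a transcript is determined by the concatenation of Alice's messages. By Eq~(\ref{eq:T}), she sends at most $c(rt)^2/s<T$ bits. Hence $\pi$ takes at most $2^T$ values. Let $\Pi$ be the set of at most $s+1$ transcripts given by Proposition~\ref{prop:cover} for $W:=\UNSAT_s$.

Our circuit has $R$, $\Phi$, the encoder, and $\Pi$ built in. Of each answer of Bob, it keeps only the $N^{O(1)}$ bits that Alice has time to read. On input $x\in\bits^s$, it guesses a tuple $\bx\in(\bits^s)^T$ that contains $x$, the coins of Alice, and a transcript in $\Pi$. It constructs $G(\bx)$ and simulates Alice, taking Bob's answers from the transcript. It accepts iff her messages are exactly those of the transcript and the run is rejecting. The circuit has size $N^{O(1)}$.

Every $x\in\UNSAT_s$ is accepted, by the choice of $\Pi$. Conversely, suppose $x$ is accepted. The transcripts in $\Pi$ contain Bob's true answers to their messages, so the simulation is a true rejecting run on $G(\bx)$. Therefore no entry of $\bx$ is in $\SAT$, and in particular $x\in\UNSAT_s$.
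\end{proof}

\subsection*{Analysis of the Gap}

\begin{proof}[Proof of Claim~\ref{clm:yes}]
Suppose row $\bx_i$ contains a satisfiable formula, and let $z$ be the indicator vector of $I:=I(i,\Enc(\bx_i))$. Together with the selection of $M_i$, the row $\mathbf{y}:=\bx_i$, and suitable $h$ and $w$, this is an input accepted by $\cC$. Extend it to a satisfying assignment of $\Phi$.

Let $S$ contain $\mathsf{T}_\xi$ for each true variable and $\mathsf{F}_\xi$ for each false variable. In each triangle, choose a corner whose literal is true and add the other two corners to $S$. Then $\card{S}=K$, and $S$ covers the edges of the first two steps.

For Step~\ref{step:data}, it suffices to show that no stored edge $(u,v)$ has both endpoints in $I$, as then $\mathsf{F}_{z_u}\subseteq S$ or $\mathsf{F}_{z_v}\subseteq S$. Since $I\subseteq V(M_i)$ and $M_i$ is induced, such an edge would belong to $M_i$. But $I$ omits the left endpoint of every stored edge of $M_i$.
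\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:no}]
Let $S$ be a minimum vertex cover of $G(\bx)$. The vertices of any one set $\mathsf{T}_\xi$ or $\mathsf{F}_\xi$ have the same neighbors. If one of them is outside $S$, then all these neighbors are in $S$ and the others are not needed. So $S$ contains each of these sets entirely or not at all. It contains at least one of $\mathsf{T}_\xi$ and $\mathsf{F}_\xi$; call $\xi$ \emph{doubled} if it contains both. It contains at least two corners of each triangle; call a clause \emph{full} if it contains all three. Then
\begin{equation}\label{eq:excess}
\card{S}-K=\#\set{\text{full clauses}}+\sum_{\xi\text{ doubled}}(\mathrm{occ}(\xi)+1).
\end{equation}
Define an assignment $\sigma$ by setting $\xi$ to false iff $\mathsf{F}_\xi\subseteq S$. It has the following two properties.
\begin{itemize}
\item \emph{$\sigma$ violates at most $\card{S}-K$ clauses.} Consider a clause that is not full and has no doubled variable. One of its corners is outside $S$. If the literal of this corner is $\neg\xi$, then $\mathsf{F}_\xi\subseteq S$ and $\xi$ is false. If it is $\xi$, then $\mathsf{T}_\xi\subseteq S$, and $\xi$ is true because it is not doubled. So the clause is satisfied. By Eq~(\ref{eq:excess}), there are at most $\card{S}-K$ other clauses.

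\item \emph{On $X$, $\sigma$ has distance at least $\gamma r^2$ from every input accepted by $\cC$.} Fix an accepted input, with vector $z^\star$, selected matching $M_i$, and row $\mathbf{y}$. By (C1), $\mathbf{y}$ has an entry in $\SAT$, so $\mathbf{y}\neq\bx_i$. By Proposition~\ref{prop:code}, at least $\gamma r^2$ positions $j$ have $\Enc(\bx_i)_j=1$ and $\Enc(\mathbf{y})_j=0$. Let $(u,v)$ be the $j$-th edge of $M_i$ for such a $j$. By (C2), $z^\star_u=z^\star_v=1$. On the other hand, $(u,v)$ is stored, so $S$ contains $\mathsf{F}_{z_u}$ or $\mathsf{F}_{z_v}$, and $\sigma$ sets $z_u$ or $z_v$ to false. These edges are vertex-disjoint, so each gives a different disagreement.
\end{itemize}
By Proposition~\ref{prop:pcp}, and since $\card{X}\leq 6N^2$ and $K\leq 14m$,
\[
\card{S}-K\ \geq\ \rho\cdot\frac{\gamma r^2}{6N^2}\cdot m\ \geq\ \frac{\rho\gamma}{84}\cdot\Big(\frac{r}{N}\Big)^2\cdot K\ >\ c\cdot\Big(\frac{r}{N}\Big)^2\cdot K.\qedhere
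\]
\end{proof}

\section{Ratios Close to One}\label{sec:polylog}

We now apply Lemma~\ref{lem:main} to the graphs of Proposition~\ref{prop:rs} with $P$ polynomial in $d$.

\begin{theorem}[Formalizing Result~\ref{res:polylog}]\label{thm:polylog}
Let $b>0$ and $0\leq\theta<b/(b+4)$ be constants. If vertex cover has a $(1+(\log n)^{-b})$-approximate protocol of cost $O(n^{1+\theta})$, then $\collapse$.
\end{theorem}

Result~\ref{res:polylog} is the case $b=4/\delta$ and $\theta=1-\delta$, for which $b/(b+4)=1/(1+\delta)>\theta$.

\begin{proof}
Let $a:=b/4$ and $\eta:=a/(a+1)-\theta$, so that $0<\eta<1$. For each $d\geq 2$, consider the graph of Proposition~\ref{prop:rs} with $P:=\lceil d^a\rceil$. As $d\to\infty$,
\[
\log N=(1+a+o(1))\cdot d\log d,\qquad r=N^{1-o(1)},\qquad t\geq N^{a/(a+1)-o(1)}.
\]
Given a sufficiently large $s$, choose the least $d$ for which $N\geq s^{C/\eta}$. The ratio between consecutive values of $\log N$ tends to one, so $N\leq s^{2C/\eta}$. Also, $s^C\leq N^\eta\leq r$. We check the two remaining conditions of Lemma~\ref{lem:main} for $N^2\leq n\leq N^2\log^C N$.
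\begin{itemize}
\item \emph{Ratio.} Since $P\leq 2d^a$, we have $(r/N)^2\geq 1/(64P^4)\geq 2^{-10}d^{-b}$. Since $\log n\geq d\log d$, for large $d$,
\[
(\log n)^{-b}\leq d^{-b}(\log d)^{-b}\leq c\cdot(r/N)^2.
\]
\item \emph{Cost.} The cost is at most $N^{2+2\theta+o(1)}$. Since $s\leq N^\eta$,
\[
c\cdot(rt)^2/s\geq N^{2+2a/(a+1)-\eta-o(1)}=N^{2+2\theta+\eta-o(1)},
\]
which exceeds the cost for large $d$.
\end{itemize}
Thus $\UNSAT_s$ has a nondeterministic circuit of size $N^{O(1)}=s^{O(1)}$ for every large $s$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:polylog} also excludes an exponential dependence on $1/\eps$, if the exponent is small enough. Fix $\delta\in(0,1)$ and let $f(\eps):=2^{\eps^{-\delta/5}}$. Suppose a scheme takes $\eps$ as input, runs in time $f(\eps)\cdot n^{O(1)}$, and yields $(1+\eps)$-approximate kernels with $O(f(\eps)\cdot k^{2-\delta})$ bits. For $\eps=(\log n)^{-4/\delta}$ we have $f(\eps)=n^{o(1)}$, so the theorem applies with $b=4/\delta$ and any $\theta$ strictly between $1-\delta$ and $1/(1+\delta)$.
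\end{remark}

\section{Constant Ratios}\label{sec:constant}

For a constant gap, we keep $P$ constant. The number of matchings is then subpolynomial in $N$, which is why the assumption becomes slightly stronger.

\begin{theorem}[Formalizing Result~\ref{res:constant}]\label{thm:constant}
There is an absolute constant $\eps_0>0$ for which the following holds. If vertex cover has a $(1+\eps_0)$-approximate protocol of cost $O(n^{1+1/(2\log\log n)})$, then the sets $\UNSAT_s$ have nondeterministic circuits of size $s^{O(\log\log s)}$.
\end{theorem}

\begin{proof}
Let $\eps_0:=c/800^2$. Given a sufficiently large $s$, apply Proposition~\ref{prop:rs} with $P:=10$ and $d:=\lceil 2\log s\rceil$. This gives
\[
N=(20d)^d=s^{O(\log\log s)},\qquad r\geq N/800,\qquad t\geq 2^d/(100d).
\]
We have $s^C\leq 2^{Cd/2}\leq r$ and $\eps_0\leq c(r/N)^2$. Let $N^2\leq n\leq N^2\log^C N$. Then $\log n=(2+o(1))\,d\log d$ and $\log\log n=(1+o(1))\log d$, so the cost is at most $N^2\cdot 2^{(1+o(1))d}$. On the other hand, since $s\leq 2^{d/2}$,
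\[
c\cdot(rt)^2/s\geq N^2\cdot 2^{(3/2-o(1))d}.
\]
Lemma~\ref{lem:main} therefore applies, and gives a circuit of size $N^{O(1)}=s^{O(\log\log s)}$.
\end{proof}

\section{The Optimal Exponent}\label{sec:exponent}

Lemma~\ref{lem:main} makes no assumption about the structure of the RS graph. In this section, we show that its exponent is matched by a protocol.

\begin{theorem}[Formalizing Result~\ref{res:exponent}]\label{thm:exponent}
Let $\delta\in(0,1)$ be a constant.
\begin{enumerate}
\item For every constant $\eps\in(0,1)$, vertex cover has a deterministic $(1+\eps)$-approximate protocol in which Alice sends $O(\tau(G)^{1+\thRS+\delta})$ bits.
\item There is a constant $\eps>0$ such that, if vertex cover has a $(1+\eps)$-approximate protocol of cost $O(n^{1+\thRS-\delta})$, then $\UNSAT_s$ has nondeterministic circuits of size $s^{O(1)}$ for infinitely many $s$.
\end{enumerate}
\end{theorem}

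\begin{proof}[Proof of Part 2]
By the definition of $\thRS$, there is a $\beta>0$ such that $(N,r,t)$-RS graphs with $r\geq\beta N$ and $t\geq N^{\thRS-\delta/2}$ exist for infinitely many $N$. As $\thRS\leq 1$, we may take $t\leq N$. Let $\eps:=c\beta^2$. For each sufficiently large such $N$, let $s:=\lfloor N^{\delta/(2C)}\rfloor$, so that $s^C\leq N^{\delta/2}\leq r$. For $N^2\leq n\leq N^2\log^C N$, the cost is at most $N^{2+2\thRS-2\delta+o(1)}$, whereas
\[
c\cdot(rt)^2/s\geq c\beta^2\cdot N^{2+2\thRS-3\delta/2}.
\]
Lemma~\ref{lem:main} gives circuits of size $N^{O(1)}=s^{O(1)}$ for these infinitely many values of $s$.
\end{proof}

For Part 1, we use the theorem of Nemhauser and Trotter~\cite{NT75}. It finds in polynomial time disjoint sets $S_0,V_0$ of vertices such that, for $G_0:=G[V_0]$, adding $S_0$ to any vertex cover of $G_0$ gives a vertex cover of $G$, and
\[
\tau(G)=\card{S_0}+\tau(G_0),\qquad \card{V_0}\leq 2\tau(G_0).
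\]
Let $n_0:=\card{V_0}$ and $r:=\lceil\eps n_0/4\rceil$. As in~\cite{FLLSTZ23}, the protocol grows a subgraph until a minimum cover of the subgraph nearly covers the input. It differs from theirs in that it samples no edges and adds only one matching in each round.

\begin{tbox}
\underline{A $(1+\eps)$-approximate protocol for vertex cover.}
\begin{enumerate}
\item Alice computes $S_0$ and $G_0$, renames $V_0$ as $[n_0]$, and sets $S:=\emptyset$.
\item\label{step:loop} Alice computes a maximal matching $M$ of $G_0-S$. If $\card{M}\leq\eps n_0/4$, she outputs $S_0\cup S\cup V(M)$ and stops.
\item Otherwise, she sends $r$ edges of $M$. Bob answers with a minimum vertex cover of all the edges he has received so far. Alice sets $S$ to this cover and returns to Step~\ref{step:loop}.
\end{enumerate}
\end{tbox}

The set $S$ covers all edges sent earlier, so no edge is sent twice and Alice runs in polynomial time. Her output is a vertex cover because $M$ is maximal. Since $S$ is a minimum cover of a subgraph of $G_0$, the output has size at most $\card{S_0}+\tau(G_0)+\eps n_0/2\leq(1+\eps)\tau(G)$. Each message has $O(n_0\log n_0)$ bits and $n_0\leq 2\tau(G)$, so Part 1 follows from the next lemma.

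\begin{lemma}\label{lem:rounds}
Alice sends $O(n_0^{\thRS+\delta/2})$ messages.
\end{lemma}

The matchings she sends form an \emph{ordered} RS graph in the sense of Behnezhad and Ghafari~\cite{BG24}. The proof below is Pratt's conversion of ordered RS graphs to RS graphs~\cite{Pratt25}, written for bipartite graphs.

\begin{proof}
Let $M_1,\ldots,M_t$ be the matchings sent. The set $V(M_i)$ is disjoint from a cover of $M_1\cup\cdots\cup M_{i-1}$. Hence,
\begin{equation}\label{eq:ordered}
\text{if an edge of $M_j$ has both endpoints in $V(M_i)$, then $j\geq i$.}
\end{equation}
Take a left and a right copy of $V_0$, and replace each edge $\set{u,v}$ by the two edges $(u,v)$ and $(v,u)$. We obtain edge-disjoint bipartite matchings of size $2r\geq\eps n_0/2$ that still satisfy~(\ref{eq:ordered}).

Let $h\geq 2$ be a constant. For $a\in[t]^h$, let $M_a$ be the coordinatewise product of the bipartite matchings $M_{a_1},\ldots,M_{a_h}$. This is a matching of size $(2r)^h$ between two copies of $V_0^h$. Keep only the tuples $a$ that have the most common sum of coordinates; there are at least $t^{h-1}/h$ of them. If $a$ and $a'$ are kept and an edge of $M_{a'}$ has both endpoints in $V(M_a)$, then $a'\geq a$ in every coordinate by~(\ref{eq:ordered}), and so $a'=a$. The kept matchings thus form an RS graph, and
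\[
t^{h-1}/h\ \leq\ \RS\big(n_0^h,\ (\eps/2)^h\cdot n_0^h\big)\ =\ O\big(n_0^{h(\thRS+\delta/4)}\big).
\]
It remains to choose $h$ so large that $\frac{h}{h-1}(\thRS+\delta/4)\leq\thRS+\delta/2$.
\end{proof}

\appendix

\section{Missing Details and Proofs}\label{app:appendix}

\subsection{Proof of Proposition~\ref{prop:cover}}\label{app:cover}

\begin{proof}
Start with $\Pi=\emptyset$. Let $W'\subseteq W$ be the set of strings that are not yet an entry of any tuple $\bx$ with $\pi(\bx)\in\Pi$. If $W'\neq\emptyset$, then $\pi$ takes some value on at least $(\card{W'}/2)^T$ tuples of $(W')^T$. These tuples have at least $\card{W'}/2$ distinct entries in total, as fewer strings cannot form that many tuples. Adding this value to $\Pi$ therefore removes at least half of $W'$. Since $\card{W}\leq 2^s$, the set $W'$ is empty after at most $s+1$ steps.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:rs}}\label{app:rs}

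\begin{proof}
We first choose a set of directions. The squared norms of the vectors in $\set{0,\ldots,P-1}^d$ take at most $dP^2$ values. So at least $P^d/(dP^2)$ of these vectors have the same squared norm $Q\leq dP^2$. The number of $y\in\mathbb{Z}^d$ with $\|y\|^2\leq d$ is at most
\[
\sum_{y\in\mathbb{Z}^d}e^{d-\|y\|^2}=\Big(e\cdot\sum_{j\in\mathbb{Z}}e^{-j^2}\Big)^d\leq 5^d.
\]
A greedy choice thus gives a set $D\subseteq\set{0,\ldots,P-1}^d$ of at least $(P/5)^d/(dP^2)$ vectors of squared norm $Q$ whose pairwise squared distances are at least $d$. Let $\mu:=2dP^2$. For distinct $v,w\in D$, we have $\ip{v-w}{v}=\|v-w\|^2/2$ and $\ip{w}{v}\geq 0$, and hence
\begin{equation}\label{eq:gap}
d/2\ \leq\ \ip{v-w}{v}\ \leq\ Q\ \leq\ \mu-d/2.
\end{equation}

Both sides of the graph are copies of $[2dP]^d$, so $N=(2dP)^d\geq\card{D}$. The smaller box $B:=[2dP-P]^d$ has $N(1-\frac{1}{2d})^d\geq N/2$ points. Split $[0,\mu)$ into $4P^2$ half-open intervals of length $d/2$. For each $v\in D$, by averaging, there is a set $A_v\subseteq B$ of $r:=\lceil N/(8P^2)\rceil$ points $x$ for which the values $\ip{x}{v}\bmod \mu$ all lie in one interval. Let $M_v$ join each $x\in A_v$ on the left to $x+v$ on the right. These $\card{D}$ matchings are edge-disjoint, and the graph is their union.

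Suppose an edge $(x,x+w)$ of $M_w$ has both endpoints in $V(M_v)$. Then $x\in A_v$ and $x+w=x'+v$ for some $x'\in A_v$. So $\ip{v-w}{v}=\ip{x}{v}-\ip{x'}{v}$ is congruent modulo $\mu$ to a number of absolute value less than $d/2$. By~(\ref{eq:gap}), this forces $w=v$. Therefore $M_v$ is induced.
\end{proof}

\subsection{Other Vertex Deletion Problems}\label{app:other}

Our lower bounds for lossy kernels also hold for feedback vertex set and odd cycle transversal, parameterized by the solution size. We use the standard reduction. Given an $n$-vertex graph $G$, add for each edge a new vertex adjacent to both of its endpoints. Deleting a vertex cover of $G$ from the new graph leaves a forest. Conversely, any set that meets all the new triangles becomes a vertex cover of $G$, of no larger size, when each new vertex in it is replaced by one of its neighbors. So both problems have optimum $\tau(G)$ on the new graph.

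Now run an $\alpha$-approximate kernel for either problem with $k:=n$, and lift an optimal solution of the reduced instance to a solution $F$. In the convention of~\cite{LPRS17}, this guarantees $\min\set{\card{F},n+1}\leq\alpha\cdot\tau(G)$. The vertex cover obtained from $F$ has size at most $\min\set{\card{F},n}$. Hence a kernel with $q(k)$ bits gives an $\alpha$-approximate protocol for vertex cover of cost $O(q(n))$, and Theorems~\ref{thm:polylog} and~\ref{thm:constant} apply.

\end{document}
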